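\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Wandering domains and uniformly quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan proved that a rational map has no wandering domains, and Fatou and Julia proved that it has only finitely many attracting cycles. Here, we show that both theorems fail for uniformly quasiregular mappings of $S^n$ in every dimension $n\geq 3$. For each $d\geq 3$, we construct a uniformly quasiregular mapping of polynomial type and degree $d$ whose Fatou set consists of the basin of infinity and infinitely many round balls, all of which wander. More generally, every self-map of the positive integers occurs as the first return map on a family of Fatou components, with a bound on the dilatation of the iterates that depends only on $n$ and $d$.
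\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The Fatou set of a rational map is the largest open set on which its iterates form a normal family. Three theorems describe the dynamics there. The periodic components can be classified, there are only finitely many of them, and every component is eventually periodic. The last statement is the No Wandering Domains Theorem of Sullivan \cite{Su85}.

In higher real dimensions, the role of rational maps is taken by uniformly quasiregular mappings of $S^n$, that is, quasiregular mappings whose iterates obey a common bound on the dilatation. They were introduced by Iwaniec and Martin \cite{IM}. Miniowitz's version of Montel's Theorem \cite{Min} applies to the iterates, and so the Fatou and Julia sets can be defined through normality exactly as in the plane. Fletcher and Nicks \cite{FN} give a unified treatment of the underlying normal family theory, and use it to characterize the Julia set by the failure of a uniform H\"older estimate. We refer to \cite{Berg} for a survey of quasiregular dynamics.

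It is then a basic problem to decide how much of the structure of the Fatou set survives. For $n=2$ all of it does, because a uniformly quasiregular mapping of $S^2$ is quasiconformally conjugate to a rational map, see \cite{Hink}. For $n\geq 3$, Hinkkanen, Martin and Mayer \cite{HMM} classified the periodic components, see also \cite{Fl}. The other two theorems have remained out of reach, and examples have been scarce. Even mappings with infinitely many Fatou components appeared only recently, in work of Martin and Peltonen \cite{MP} and of Fletcher and Martin \cite{FM}. The latter paper also proves that a uniformly quasiregular mapping which expands uniformly near its Julia set has no wandering domains and only finitely many periodic components. To our knowledge, neither conclusion had been proved or disproved in general in any dimension $n\geq 3$. The purpose of this paper is to disprove both, in all these dimensions.

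Wandering domains are known in several neighbouring settings: for transcendental entire functions \cite{Baker}, for $p$-adic polynomials \cite{Ben}, and for polynomial maps in two complex variables \cite{ABDPR}. Nicks \cite{Nicks} constructed one for a planar quasiregular mapping of polynomial type, which by the above cannot be uniformly quasiregular. The bound on the dilatation of the iterates is the main difficulty in our setting, since for $n\geq 3$ the only conformal mappings are M\"obius maps and there is no measurable Riemann mapping theorem.

\subsection{Outline of the paper}

Our main result is Theorem \ref{thm:main}. Given $n\geq 3$, $d\geq 3$ and any function $\sigma:\N\to\N$, it provides a uniformly quasiregular mapping $f:\R^n\to\R^n$ of polynomial type and degree $d$, together with round balls $U_1,U_2,\ldots$ that are Fatou components, such that the orbit of $U_j$ first returns to this family at $U_{\sigma(j)}$. Every bounded Fatou component lands on some $U_j$. The choice $\sigma(j)=j+1$ gives wandering domains, and $\sigma(j)=j$ gives infinitely many superattracting cycles.

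The mechanism is that for $n\geq 3$ a mapping of degree two can branch along a whole line. We can therefore insert copies of a quadratic power mapping at infinitely many points of this line without raising the degree. Each copy supplies enough contraction to carry a ball through a long excursion near a repelling fixed point and back onto another copy. An orbit may then enter the region where $f$ is not conformal infinitely often. We keep the dilatation bounded by arranging that, whenever an orbit leaves a chain of power mappings and does not go on to escape, the composition along the chain is exactly a similarity.

In section 2, we collect preliminary material and two tools for modifying mappings. In section 3, we describe power mappings of every degree and relate them to the winding map. In section 4, we construct $f$ and prove in Theorem \ref{thm:uqr} that it is uniformly quasiregular. In section 5, we determine its Fatou and Julia sets.

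Several ingredients have earlier sources. The power mappings are a variant of those of Mayer \cite{Mayer}. Making a mapping conformal on selected balls, and sending everything else to a harmless region, is the conformal trap method of \cite{IM,Martin}. For $d=3$, the underlying configuration imitates the cubic polynomials with one escaping critical point studied by Branner and Hubbard \cite{BH}. The balance between strong contraction and increasingly long expanding excursions also occurs in the wandering domains of Benedetto \cite{Ben} and Bishop \cite{Bishop}.

\section{Quasiregular mappings}

{\bf Notation:} Throughout, $n\geq 3$, $\N=\{1,2,\ldots\}$ and $S^n=\R^n\cup\{\infty\}$. Balls are open and Euclidean unless stated otherwise. If $B=B(x,r)$ and $t>0$, then $tB$ denotes the concentric ball $B(x,tr)$, whereas $t\cdot B$ denotes the image of $B$ under $y\mapsto ty$. We set $c=(0,\ldots,0,1)\in\R^n$.

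\subsection{Preliminaries}

At a point where $f$ is differentiable with Jacobian $J_f(x)>0$, let
\[ K(x,f)=\max\left\{ \frac{|Df(x)|^n}{J_f(x)},\ \frac{J_f(x)}{\min_{|v|=1}|Df(x)v|^n}\right\}. \]
A continuous mapping in $W^{1,n}_{loc}$ is {\it $K$-quasiregular} if, at almost every $x$, either $Df(x)=0$, or $J_f(x)>0$ and $K(x,f)\leq K$. The least such $K$ is denoted by $K(f)$. An injective quasiregular mapping is {\it quasiconformal}, so that quasiconformal mappings preserve orientation.

We use the following facts from \cite{Rickman,Vaisala}. A non-constant quasiregular mapping is open, discrete and differentiable almost everywhere with positive Jacobian. Preimages of null sets are null, and so is the image of the {\it branch set}, where the mapping fails to be locally injective. Compositions of quasiregular mappings are quasiregular, and $K(x,f)$ is submultiplicative under composition. A locally uniform limit of $K$-quasiregular mappings is $K$-quasiregular, and a non-constant locally uniform limit of $K$-quasiconformal homeomorphisms of $\R^n$ is again one. Finally, if two $K$-quasiregular mappings of $\R^n$ agree on a sphere, then using one inside and the other outside gives a $K$-quasiregular mapping.

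A quasiregular mapping $f:\R^n\to\R^n$ is of {\it polynomial type} if $f(x)\to\infty$ as $x\to\infty$. It then extends to a quasiregular mapping of $S^n$. Its degree is the number of preimages of any point outside the image of the branch set.

\begin{definition}
A mapping $f:S^n\to S^n$ is {\it uniformly $K$-quasiregular} if every iterate $f^m$ is $K$-quasiregular. The {\it Fatou set} $F(f)$ consists of the points near which the iterates form a normal family, and the {\it Julia set} $J(f)$ is its complement. A component $U$ of $F(f)$ is a {\it wandering domain} if the sets $f^m(U)$, $m\geq 0$, lie in pairwise distinct components of $F(f)$.
\end{definition}

An attracting cycle is {\it superattracting} if it meets the branch set. The only normality criterion we need is that a uniformly bounded family of $K$-quasiregular mappings is normal, see \cite{Min} or \cite[Section 3]{FN}.

\subsection{Local modifications}

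The first tool is the quasiconformal Annulus Theorem, in the following qualitative form. We will apply it only finitely many times.

\begin{theorem}[Sullivan \cite{Su79}, see Tukia and V\"ais\"al\"a \cite{TV}]
\label{thm:annulus}
Let $\psi$ be a quasiconformal mapping of a neighbourhood of $x_0\in\R^n$ into $\R^n$. Then some quasiconformal homeomorphism of $\R^n$ agrees with $\psi$ near $x_0$ and with the identity outside a compact set.
\end{theorem}

If $\psi(x_0)=x_0$, the compact set can be placed in any given neighbourhood of $x_0$. To see this, conjugate by a radial quasiconformal map which is the identity near $x_0$ and shrinks a large ball about $x_0$ into that neighbourhood.

The second tool will be applied infinitely many times, and so we need uniform constants. The similarity in its conclusion is allowed to reverse orientation.

\begin{lemma}
\label{lem:straight}
For each $C\geq 1$ there exist $\delta\in(0,1)$ and $K_1\geq 1$, depending only on $n$ and $C$, with the following property. Let $B$ be a ball of radius $r$, let $\mu>0$, and let $\psi:B\to\R^n$ be a smooth embedding with
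\begin{equation}
\label{eq:tame}
C^{-1}\mu|v|\leq |D\psi(x)v|\leq C\mu|v|, \qquad |D^2\psi(x)|\leq C\mu/r
\end{equation}
for all $x\in B$ and $v\in\R^n$. Then there is a $K_1$-quasiconformal diffeomorphism $\theta$ of $B$, fixing the centre and equal to the identity outside $\frac12 B$, such that $\psi\circ\theta$ is a similarity of ratio $\mu$ on $\delta B$.
\end{lemma}

\begin{proof}
We may assume that $B=B(0,1)$, $\mu=1$ and $\psi(0)=0$. All constants below depend only on $n$ and $C$. Put $A=D\psi(0)$. Since $\psi(B)\supset B(0,1/C)$, the map $h=\psi^{-1}\circ A$ is defined on $B(0,C^{-2})$. It satisfies $h(0)=0$, $Dh(0)=I$ and $|D^2h|\leq C'$.

Fix a smooth function $\chi:\R^n\to[0,1]$ which equals $1$ on $B(0,1)$ and has support in $B(0,2)$. For $0<\eta<1/(4C^2)$, the map
\[ \theta_1(x)=x+\chi(x/\eta)(h(x)-x), \]
extended by the identity, satisfies $|D\theta_1-I|\leq C''\eta$. Fix $\eta$ with $C''\eta\leq 1/2$. Then $\theta_1$ is a $2$-bi-Lipschitz diffeomorphism of $\R^n$, and $\psi\circ\theta_1=A$ on $B(0,\eta)$.

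Write $A=O\exp(Y)$, with $O$ orthogonal, $Y$ symmetric and $|Y|\leq\log C$. Let $\theta_2$ be the time-one map of the vector field $-\chi(x/\eta)Yx$. The Lipschitz constant of this field, and hence the bi-Lipschitz constant of $\theta_2$, is bounded in terms of $n$ and $C$. If $|x|<\eta/C$, then $\exp(-tY)x\in B(0,\eta)$ for $0\leq t\leq 1$, and so $\theta_2(x)=\exp(-Y)x$ and $\psi(\theta_1(\theta_2(x)))=Ox$. We take $\theta=\theta_1\circ\theta_2$ and $\delta=\eta/C$.
\end{proof}

\subsection{The winding map}

The winding map
\[ w(r\cos\vartheta,r\sin\vartheta,x_3,\ldots,x_n)=(r\cos2\vartheta,r\sin2\vartheta,x_3,\ldots,x_n) \]
is quasiregular of degree two. For $r\geq 0$ and $t\in\R$, it satisfies
\begin{equation}
\label{eq:w}
|w(x)|=|x|,\qquad w(rx)=rw(x),\qquad w(x+tc)=w(x)+tc.
\end{equation}
The last identity holds because $c$ lies on the axis $\{x_1=x_2=0\}$. It has no counterpart in the plane, and it is the essential use of the hypothesis $n\geq 3$.

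\begin{lemma}
\label{lem:fibres}
Let $B$ be $\R^n$ or a ball centred at $0$. Suppose that $\psi:B\to\R^n$ is quasiregular, and that $\psi(x)=\psi(y)$ if and only if $w(x)=w(y)$. Then $\psi=\alpha\circ w$, where $\alpha$ is quasiconformal on $B$.
\end{lemma}

\begin{proof}
The equation defines an injective map $\alpha$ on $w(B)=B$, which is continuous because $w$ is open. Away from the axis, $\alpha$ is locally the composition of $\psi$ with a branch of $w^{-1}$, and so has dilatation at most $K(\psi)K(w)$. The axis is removable by \cite[Theorem 35.1]{Vaisala}.
\end{proof}

\section{Power mappings}

\subsection{A flat model}

Following Mayer \cite{Mayer}, we obtain power mappings by conjugating a piecewise similarity with a Zorich-type map. We use a box whose sides are in geometric progression, as for A-series paper, so that every degree is available.

Let $d\geq 2$ be an integer, let $\lambda=d^{1/(n-1)}$, and set
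\[ Q=[0,1]\times[0,\lambda]\times\cdots\times[0,\lambda^{n-2}]\subset\R^{n-1}. \]
Cut $Q$ into the boxes $Q_k=\{s\in Q: k\leq\lambda s_{n-1}\leq k+1\}$, for $0\leq k\leq d-1$. The map
\[ \ell(s)=\bigl(\dist(\lambda s_{n-1},2\Z),\lambda s_1,\ldots,\lambda s_{n-2}\bigr) \]
sends each $Q_k$ onto $Q$ by a similarity of ratio $\lambda$, whose determinant has sign $(-1)^{n+k}$.

Let $M$ consist of two copies of the beam $Q\times\R$, glued along $\partial Q\times\R$ and equipped with the length metric. We write its points as $\xi=(s,t,\iota)$, where $\iota=\pm1$ specifies the copy, and call $t$ the {\it height} of $\xi$. Define $L:M\to M$ by
\[ L(s,t,\iota)=(\ell(s),\lambda t,(-1)^{n+k}\iota),\qquad s\in Q_k. \]
This is well defined and continuous because $\ell(\partial Q_k)=\partial Q$. The preimage of either open beam consists of $d$ disjoint thinner open beams, each mapped onto it by a similarity of ratio $\lambda$.

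\begin{definition}
A ball $B$ in one of the two beams is {\it admissible} if $2B$ lies in the interior of that beam.
\end{definition}

An admissible ball $B$ has radius at most $1/4$. Its preimage under $L$ consists of $d$ disjoint admissible balls, each mapped onto $B$ by a similarity.

Let $s^0$ be the centre of $Q$ and let $a_i(s)$ be the distances from $s$ to the facets of $Q$. Set $u=(\sum_i 1/a_i)^{-1}$ in the interior of $Q$ and $u=0$ on $\partial Q$, and define
\[ Z(s,t,\iota)=e^t\,\frac{(s-s^0,\iota u(s))}{|(s-s^0,\iota u(s))|}. \]
Note that $Z(s^0,t,\iota)=\iota e^tc$ and that $\dist(s^0,\partial Q)=1/2$.

\begin{lemma}
\label{lem:Z}
The map $Z:M\to\R^n\setminus\{0\}$ is a locally bi-Lipschitz homeomorphism. There is $C_0=C_0(n,d)\geq1$ such that, on every admissible ball whose centre has height $t$, the map $Z$ is smooth and satisfies \eqref{eq:tame} with $C=C_0$ and $\mu=e^t$.
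\end{lemma}

\begin{proof}
The function $u$ is concave, being a multiple of the harmonic mean of positive affine functions. From $u\leq a_i$ and $Du=\sum_i(u/a_i)^2Da_i$, we see that $u$ is Lipschitz and that $|D^2u(s)|\leq C/\dist(s,\partial Q)$. The two Lipschitz graphs $(s-s^0,\pm u(s))$ form the boundary of a convex body with $0$ in its interior, and radial projection from this boundary to the unit sphere is bi-Lipschitz. This proves the first claim, and shows that in the open beams
\[ C^{-1}e^t|v|\leq|DZ\,v|\leq Ce^t|v|,\qquad |D^2Z|\leq Ce^t/\dist(s,\partial Q). \]
On an admissible ball of radius $r$, we have $\dist(s,\partial Q)\geq r$ and the height varies by at most $1/2$. The second claim follows.
\end{proof}

The {\it power mapping} of degree $d$ is $P_d=Z\circ L\circ Z^{-1}$, with $P_d(0)=0$. It satisfies
\begin{equation}
\label{eq:P}
|P_d(x)|=|x|^{\lambda},\qquad P_d(rx)=r^{\lambda}P_d(x)\quad\text{for } r>0.
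\end{equation}

\begin{lemma}
\label{lem:P}
The mapping $P_d$ is uniformly quasiregular, of polynomial type and degree $d$. Moreover:
\begin{enumerate}[(i)]
\item there are quasiconformal mappings $\alpha,\beta$, defined near $0$, with $P_d\circ\beta=\alpha\circ w$ near $0$;
\item $P_2=\alpha\circ w\circ O$ on $\R^n$, for some quasiconformal $\alpha:\R^n\to\R^n$ and some $O\in SO(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Z} and \eqref{eq:P}, $P_d$ is locally Lipschitz. The restrictions of $Z$ to the two beams differ by a reflection, so the sign in the definition of $L$ makes the Jacobian of $P_d$ positive almost everywhere. Since $L^m$ is a similarity near almost every point, Lemma \ref{lem:Z} bounds the dilatation of $P_d^m=Z\circ L^m\circ Z^{-1}$ independently of $m$. The remaining assertions in the first sentence follow from \eqref{eq:P} and the description of the preimages of the beams.

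For (i), take a point of $M$ with $\lambda s_{n-1}=1$ and $s_1=0$, and with $s_2,\ldots,s_{n-2}$ interior to their intervals. Near it we have bi-Lipschitz coordinates $y=(y_1,y_2,y')$, where $y_1=\lambda s_{n-1}-1$, $y_2=\iota s_1$, and $y'$ is $(s_2,\ldots,s_{n-2},t)$, translated so that our point is $y=0$. The image under $L$ determines, and is determined by, the data $|y_1|$, $|y_2|$, $y'$ and the sign of $y_1y_2$. Thus $L$ has the same fibres as $w$ in these coordinates. Let $\beta$ be $Z$ expressed in these coordinates, with the sign of $y_n$ changed if necessary so that $\beta$ preserves orientation. Lemma \ref{lem:fibres} applies to $P_d\circ\beta$.

For (ii), let $\bar s$ be the reflection of $s$ in the hyperplane $\lambda s_{n-1}=1$, which bisects $Q$ when $d=2$. The fibres of $L$ are the sets $\{(s,t,\iota),(\bar s,t,-\iota)\}$. Since $u(\bar s)=u(s)$, the fibres of $P_2$ are the orbits of the rotation which changes the signs of $x_{n-1}$ and $x_n$. Hence $P_2\circ O^{-1}$ has the same fibres as $w$ for a suitable $O\in SO(n)$, and Lemma \ref{lem:fibres} applies again.
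\end{proof}

From now on, $\lambda,M,L,Z$ and $C_0$ always refer to degree two, and we write $P=P_2$. In particular, $\lambda=2^{1/(n-1)}$. We let $\delta$ and $K_1$ be the constants of Lemma \ref{lem:straight} for $C=C_0$.

\subsection{Two auxiliary mappings}

The first of these interpolates between $P$ and $w$.

\begin{lemma}
\label{lem:E}
There exist $0<a<1<b$ and a quasiregular surjection $E:\R^n\to\R^n$ such that $E=P$ on $B(0,a)$, $E=w$ outside $B(0,b)$, and
\[ E^{-1}(B(0,a^\lambda))=B(0,a),\qquad E^{-1}(B(0,b))=B(0,b). \]
\end{lemma}

\begin{proof}
Write $P=\alpha\circ w\circ O$ as in Lemma \ref{lem:P}. By Theorem \ref{thm:annulus}, for suitable $a<1<b$ there are quasiconformal homeomorphisms $\widetilde\alpha,\widetilde O$ of $\R^n$ which equal $\alpha,O$ on $B(0,a)$ and the identity outside $B(0,b)$. Put $E=\widetilde\alpha\circ w\circ\widetilde O$. The last two claims hold because $w$ preserves modulus and $\alpha(B(0,a))=P(B(0,a))=B(0,a^\lambda)$.
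\end{proof}

The second plays the part of a polynomial with one double zero and $d-2$ simple zeros.

\begin{lemma}
\label{lem:g}
Let $d\geq3$ and let $p_0,\ldots,p_{d-3}$ be distinct points of $\R^n\setminus\{c\}$. There is a quasiregular mapping $g:\R^n\to\R^n$, equal to $P_d$ outside a compact set, such that $g(x)=w(x-c)$ near $c$, $g(x)=x-p_i$ near each $p_i$, and $g$ has no zeros other than these points.
\end{lemma}

\begin{proof}
Extend the germs $\alpha,\beta$ of Lemma \ref{lem:P}(i) by Theorem \ref{thm:annulus}. Then $g_1=\alpha^{-1}\circ P_d\circ\beta$ has degree $d$, equals $P_d$ outside a compact set, and equals $w$ on some ball $B(0,2r)$. Choose $y\in B(0,r)$ outside the image of the branch set of $g_1$. It has $d$ preimages, of which two lie in $B(0,r)$. Let $\zeta$ be a diffeomorphism with compact support in $B(0,r)$ and $\zeta(y)=0$. Set $g_2=g_1$ in $B(0,r)$ and $g_2=\zeta\circ g_1$ elsewhere. The two formulas agree near $\partial B(0,r)$. The zeros of $g_2$ are $0$ and $d-2$ further points, at each of which $g_2$ is locally injective.

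Choose a compactly supported diffeomorphism $\gamma$ of $\R^n$ which sends $c$ to $0$, sends the $p_i$ to the further zeros, and is a translation near each of $c,p_0,\ldots,p_{d-3}$. Put $g_3=g_2\circ\gamma$. Using the local inverse of $g_3$ at $p_i$, we obtain a quasiconformal germ $x\mapsto g_3^{-1}(x-p_i)$ fixing $p_i$. By the comment after Theorem \ref{thm:annulus}, these germs extend to quasiconformal homeomorphisms supported in small disjoint balls about the $p_i$. Precomposing $g_3$ with them gives $g$.
\end{proof}

\section{A family of uniformly quasiregular mappings}

Fix $d\geq3$. In this section, we associate a uniformly quasiregular mapping to each function $\sigma:\N\to\N$ whose iterates satisfy
\begin{equation}
\label{eq:nu}
\nu_j:=\sum_{k=0}^{\infty}\lambda^{-k}\sigma^k(j)<\infty\qquad\text{for all } j\in\N.
\end{equation}

\subsection{The initial mapping}

The choices in this subsection depend only on $n$ and $d$. With $a,b$ from Lemma \ref{lem:E}, set
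\[ N=\frac{4C_0}{\delta},\qquad r_0=\frac1{4N},\qquad \kappa=\frac{r_0}{2b},\qquad r_1=\kappa a^\lambda,\qquad D=B(c,r_0). \]
Note that $r_1<r_0/2$. Let $p_0=0$ and, if $d\geq 4$, choose distinct points $p_1,\ldots,p_{d-3}$ on the line $\R c$ inside $B(c,r_1/2)\setminus\{c\}$. Let $g$ be given by Lemma \ref{lem:g}, and take $R\geq2$ such that $g(x)=P_d(x)$ for $|x|\geq R$.

Choose $\epsilon>0$ so small that the balls $B(c,N\epsilon)$ and $B(p_i,N\epsilon)$, $i\geq1$, are pairwise disjoint and lie in $B(c,r_1/2)$, that the local formulas for $g$ hold on the balls making up
\[ \Omega=B(c,\epsilon)\cup\bigcup_{i=0}^{d-3}B(p_i,\epsilon), \]
and that $|g|\geq\epsilon$ outside $\Omega$. Finally, put
\[ \Lambda=R/\epsilon,\qquad f_0=\Lambda g. \]
Since $\epsilon<r_1<a^\lambda$, we have $\Lambda>\max\{2,a^{-\lambda}\}$. The origin is a repelling fixed point of $f_0$, with $f_0(x)=\Lambda x$ on $B(0,\epsilon)$, and this ball is disjoint from $D$.

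For $j\in\N$, define
\[ x_j=(1+\Lambda^{-j})c,\qquad D_j=B(x_j,r_0\Lambda^{-j}). \]
By \eqref{eq:w}, for all $x\in\R^n$ we have
\begin{equation}
\label{eq:selfsim}
\Lambda^jw(x-c)=c+\Lambda^jw(x-x_j).
\end{equation}
The balls $ND_j=B(x_j,\Lambda^{-j}/4)$ are pairwise disjoint and lie in $B(c,\epsilon)\setminus\{c\}$. We call the members of
\[ \T=\{D_j:j\in\N\}\cup\{B(p_i,\epsilon):1\leq i\leq d-3\} \]
the {\it targets}. They are centred on the line $\R c$, and
\begin{equation}
\label{eq:sep}
\text{the balls } N\Delta,\ \Delta\in\T, \text{ are pairwise disjoint and lie in } B(c,r_1/2).
\end{equation}

\subsection{Inserting power mappings}

Let $\rho_j=\kappa\Lambda^{-\nu_j}$, and set
\[ U_j=B(x_j,\rho_j),\qquad V_j=B(x_j,\kappa a\Lambda^{-j}),\qquad W_j=B(x_j,r_1). \]
Since $\nu_j-j\geq1/\lambda$ and $\Lambda>a^{-\lambda}$, we have
\[ \overline{U_j}\subset V_j\subset\tfrac12D_j\subset D_j\subset B(c,r_1/2)\subset W_j\subset D. \]
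We now build a mapping that behaves like $P$ on $V_j$ and sends $x_j$ to $x_{\sigma(j)}$. Let
\[ T_j(y)=y+\min\{1,\max\{0,2-2|y-c|/r_0\}\}\,(x_{\sigma(j)}-c). \]
The second term is $\frac12$-Lipschitz, so $T_j$ is a $2$-bi-Lipschitz homeomorphism of $\R^n$. It is the identity outside $D$ and a translation on $B(c,r_0/2)$. Define
\[ H_j(x)=T_j\Bigl(c+\kappa E\bigl(\kappa^{-1}\Lambda^j(x-x_j)\bigr)\Bigr). \]
This mapping is quasiregular on $\R^n$, with a bound on the dilatation independent of $j$ and $\sigma$. By Lemma \ref{lem:E} and \eqref{eq:selfsim},
\begin{equation}
\label{eq:H}
H_j(x)=\Lambda^jw(x-c)\ \text{ for } x\notin D_j,\qquad H_j(D_j)=D,\qquad H_j^{-1}(W_{\sigma(j)})=V_j.
\end{equation}
The definition \eqref{eq:nu} gives $\nu_{\sigma(j)}=\lambda(\nu_j-j)$, that is, $\rho_{\sigma(j)}=\kappa(\kappa^{-1}\Lambda^j\rho_j)^\lambda$. Hence, by \eqref{eq:P},
\begin{equation}
\label{eq:HP}
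H_j(x_j+\rho_jy)=x_{\sigma(j)}+\rho_{\sigma(j)}P(y)\qquad\text{whenever } x_j+\rho_jy\in V_j.
\end{equation}

We use $Z_j=x_j+\rho_jZ$ as a coordinate map from $M$ to $\R^n\setminus\{x_j\}$. The spheres $\partial U_j$, $\partial V_j$ and $\partial W_j$ correspond to the heights $0<t_j<t_j^*$ respectively, where
\[ t_j=\log a+(\nu_j-j)\log\Lambda,\qquad t_j^*=\lambda\log a+\nu_j\log\Lambda. \]
We have $\lambda t_j=t^*_{\sigma(j)}$, and \eqref{eq:HP} says that $H_j\circ Z_j=Z_{\sigma(j)}\circ L$ at heights less than $t_j$. Set
\[ \tau_{j,-1}=t_j^*,\qquad \tau_{j,k}=\lambda^{-k}t_{\sigma^k(j)}\quad\text{for } k\geq0. \]
Then $\tau_{j,k-1}=\lambda^{-k}t^*_{\sigma^k(j)}>\tau_{j,k}$ for $k\geq 0$. Moreover, $0<\tau_{j,k}\leq\lambda^{-k}\nu_{\sigma^k(j)}\log\Lambda$, and $\lambda^{-k}\nu_{\sigma^k(j)}$ is a tail of the series \eqref{eq:nu}. Therefore
\begin{equation}
\label{eq:tau}
\tau_{j,k}\ \text{ decreases strictly to } 0 \text{ as } k\to\infty.
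\end{equation}

\subsection{Straightening the coordinates}

The compositions $H_{\sigma^{k-1}(j)}\circ\cdots\circ H_j$ have bounded dilatation for as long as \eqref{eq:HP} applies. However, an orbit may leave such a chain, land in another target and begin a new chain. We next alter the coordinates so that a chain which ends in this way contributes no distortion.

Fix $j$, and let $\Delta=B(y,r)$ be a target other than $D_j$. The point $\xi=Z_j^{-1}(y)$ lies on the central line of a beam, since $y-x_j$ is a non-zero multiple of $c$. By \eqref{eq:sep}, $|y-x_j|\geq Nr$. Consequently, the ball
\[ B_{j,\Delta}=B\left(\xi,\frac{r}{\delta|y-x_j|}\right)\subset M \]
has radius at most $1/4$ and is admissible. If $t$ is the height of $\xi$, then $\rho_je^t=|y-x_j|$, and so Lemma \ref{lem:Z} gives
\[ Z_j(B_{j,\Delta})\subset B(y,C_0r/\delta)\subset N\Delta\subset W_j\setminus D_j. \]
Thus, for fixed $j$, the balls $B_{j,\Delta}$ are pairwise disjoint and lie strictly between the heights $t_j$ and $t_j^*$.

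Let $\mathcal B_j$ be the collection of all components of the sets
\[ L^{-k}\bigl(B_{\sigma^k(j),\Delta}\bigr),\qquad k\geq0,\quad \Delta\in\T\setminus\{D_{\sigma^k(j)}\}. \]
These are admissible balls. Those with a given $k$ are pairwise disjoint and lie strictly between the heights $\tau_{j,k}$ and $\tau_{j,k-1}$. Hence all the balls in $\mathcal B_j$ are pairwise disjoint. They lie in a compact part of $M$, so only finitely many have radius exceeding any given positive number.

For each $B\in\mathcal B_j$, Lemmas \ref{lem:straight} and \ref{lem:Z} provide a $K_1$-quasiconformal diffeomorphism $\theta_B$ of $B$ such that $Z\circ\theta_B$ is a similarity on $\delta B$. Let $\Theta_j:M\to M$ equal $\theta_B$ on each $B\in\mathcal B_j$ and the identity elsewhere, and set
\[ \varphi_j=Z_j\circ\Theta_j,\qquad \Phi_j=Z_j\circ\Theta_j\circ Z_j^{-1},\qquad \Phi_j(x_j)=x_j. \]

\begin{lemma}
\label{lem:phi}
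The following hold for every $j\in\N$.
\begin{enumerate}[(i)]
\item $\Phi_j$ is a $K_2$-quasiconformal homeomorphism of $\R^n$, where $K_2$ depends only on $n$.
\item $\Phi_j$ is the identity on $\overline{U_j}$ and outside $W_j$. It preserves each ball $B(x_j,\rho_je^{\tau_{j,k}})$, $k\geq-1$, and fixes its boundary pointwise.
\item For each $B\in\mathcal B_j$, the map $\varphi_j$ is a similarity on $\delta B$.
\item For each target $\Delta\neq D_j$, we have $\varphi_j(\delta B_{j,\Delta})=\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If only finitely many of the $\theta_B$ are used, we obtain a diffeomorphism of $\R^n$. As the balls are disjoint, its dilatation is bounded in terms of $n$, $C_0$ and $K_1$. The map $\Phi_j$ is a non-constant uniform limit of such diffeomorphisms, which proves (i). Part (ii) follows from the heights of the balls, and (iii) from the choice of $\theta_B$. For (iv), let $\Delta=B(y,r)$. On the ball $\delta B_{j,\Delta}$, which has radius $r/|y-x_j|$, the similarity $\varphi_j$ has ratio $|y-x_j|$ and sends the centre to $y$.
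\end{proof}

Define $G_j=\Phi_{\sigma(j)}\circ H_j\circ\Phi_j^{-1}$ on $V_j$, and $G_j=H_j$ elsewhere. By Lemma \ref{lem:phi}(ii), the two formulas agree on $\partial V_j$, and \eqref{eq:H} remains true with $G_j$ in place of $H_j$. The $G_j$ are quasiregular with a common bound on the dilatation. They agree with $H_j$ on $\overline{U_j}$, and
\begin{equation}
\label{eq:G}
G_j\circ\varphi_j=\varphi_{\sigma(j)}\circ L\qquad\text{at heights less than } t_j.
\end{equation}

\begin{definition}
\label{def:f}
The mapping $f:\R^n\to\R^n$ associated to $\sigma$ is
\[ f(x)=\begin{cases}\Lambda^{1-j}G_j(x), & x\in D_j,\ j\in\N,\\ f_0(x), & \text{otherwise.}\end{cases} \]
\end{definition}

By \eqref{eq:H}, the two formulas agree on $\partial D_j$. If we modify $f_0$ on finitely many $D_j$ only, we obtain quasiregular mappings with dilatation bounded in terms of $n$ and $d$. These converge uniformly to $f$, because $f$ and $f_0$ both map $D_j$ into $\Lambda^{1-j}\cdot D$. Hence $f$ is quasiregular with the same bound. It equals $\Lambda P_d$ near infinity, and so is of polynomial type and degree $d$. For $i\geq1$ we have $\Lambda^{-i}\cdot D\subset B(0,\epsilon)$, where $f(x)=\Lambda x$. It follows that
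\begin{equation}
\label{eq:return}
f^m=\Lambda^{m-j}G_j\quad\text{on } D_j,\qquad 1\leq m\leq j.
\end{equation}

\subsection{The dilatation of the iterates}

We first deal with orbits that start in the set
\[ X=\R^n\setminus\Bigl(\{c\}\cup\bigcup_{i=0}^{d-3}B(p_i,\epsilon)\cup\bigcup_{j\in\N}V_j\Bigr). \]

\begin{lemma}
\label{lem:escape}
If $x\in X$, then $f^m(x)\to\infty$. There is $K_3=K_3(n,d)$ such that $K(x,f^m)\leq K_3$ for almost every $x\in X$ and all $m$.
\end{lemma}

\begin{proof}
On the set $\{|x|\geq R\}$ we have $f=\Lambda P_d$ and $|f(x)|\geq2|x|$. By \eqref{eq:P}, $f^m$ is a constant multiple of $P_d^m$ there. Also, $|f(x)|\geq\Lambda\epsilon=R$ for $x\notin\Omega$.

Now let $x\in X\cap\Omega$, so that $0<|x-c|<\epsilon$. We claim that, for some $j\geq 1$, the points $f^i(x)$ with $1\leq i<j$ lie in $B(0,\epsilon)$, while $f^j(x)\notin\Omega$. Recall that $\Omega\subset B(0,\epsilon)\cup B(c,r_1/2)$. If $x\in D_j\setminus V_j$, the claim follows from \eqref{eq:return}, since $G_j(x)\in D\setminus W_{\sigma(j)}$. If $x$ lies in none of the $D_i$, let $j$ be least with $\Lambda^j|x-c|\geq\epsilon$. Then $f^j(x)=\Lambda^jw(x-c)\notin B(0,\epsilon)$, and \eqref{eq:selfsim} gives $|f^j(x)-c|=\Lambda^j|x-x_j|\geq r_0$. This proves the claim.

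Thus every orbit starting in $X$ reaches $\{|x|\geq R\}$, and all but at most two of the steps taken to get there are similarities. We may take $K_3=K(f)^2\sup_mK(P_d^m)$, or any upper bound for this that depends only on $n$ and $d$.
\end{proof}

We next follow a chain of power mappings. For $k\geq0$, write $m_{j,k}=\sum_{i=0}^{k-1}\sigma^i(j)$.

\begin{lemma}
\label{lem:chain}
For all $j,k\in\N$, we have
\begin{equation}
\label{eq:chain}
f^{m_{j,k}}\circ\varphi_j=\varphi_{\sigma^k(j)}\circ L^k\qquad\text{at heights less than }\tau_{j,k-1}.
\end{equation}
There is $K_4=K_4(n)$ such that $f^m$ is $K_4$-quasiregular on $B(x_j,\rho_je^{\tau_{j,k-1}})$ for all $m\leq m_{j,k}$.
\end{lemma}

\begin{proof}
The case $k=1$ of \eqref{eq:chain} follows from \eqref{eq:G} and \eqref{eq:return}. If $\xi$ has height less than $\tau_{j,k}$, then $L^k(\xi)$ has height less than $t_{\sigma^k(j)}$, and the same two equations give the inductive step.

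On the stated ball, it follows that for $1\leq i\leq k$ the iterate $f^{m_{j,i}}$ is a composition of $\Phi_j^{-1}$, $P^i$, $\Phi_{\sigma^i(j)}$ and two similarities. By \eqref{eq:return}, $f^m$ is a constant multiple of $f^{m_{j,i}}$ when $m_{j,i-1}<m\leq m_{j,i}$. We may therefore take $K_4=K_2^2\sup_iK(P^i)$.
\end{proof}

Let $\T_0=\T\cup\{B(0,\epsilon)\}$. The balls in $\T_0$ are pairwise disjoint, have radius at most $\epsilon$, and lie in $B(0,R)$. Their boundaries are contained in $X$.

\begin{proposition}
\label{prop:cases}
Every $x\in\R^n$ satisfies at least one of the following.
\begin{enumerate}[(i)]
\item $x\in\overline{U_j}$ for some $j$.
\item There is $q\geq0$ such that $f^q(x)\in X\cup\{c\}$ and the iterates $f^m$, $m\leq q$, are $K_4$-quasiregular near $x$.
\item There are $q\geq1$ and balls $\Delta'\subset\Delta$, with $x\in\Delta'$ and $\Delta\in\T_0$, such that $f^q$ maps $\Delta'$ by a similarity onto a member of $\T_0$. The radius of $\Delta'$ is at most half that of $\Delta$, and the iterates $f^m$, $m\leq q$, are $K_4$-quasiregular on $\Delta'$.
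\end{enumerate}
\end{proposition}

\begin{proof}
If $x\in X\cup\{c\}$, then (ii) holds with $q=0$. If $x\in B(p_i,\epsilon)$, then $f$ maps this ball onto $B(0,R)$ by a similarity of ratio $\Lambda>2$. The point $f(x)$ lies either in $X\cup\{c\}$ or in a member of $\T_0$, and so (ii) or (iii) holds with $q=1$.

It remains to consider $x\in V_j\setminus\overline{U_j}$. By \eqref{eq:tau}, the height of $\xi=\varphi_j^{-1}(x)$ lies in $[\tau_{j,k},\tau_{j,k-1})$ for some $k\geq1$. Put $q=m_{j,k}$ and $l=\sigma^k(j)$. The height of $L^k(\xi)$ lies in $[t_l,t_l^*)$, so Lemma \ref{lem:chain} gives
\[ f^q(x)=\varphi_l(L^k(\xi))\in W_l\setminus V_l. \]
If this point is in $X\cup\{c\}$, then (ii) holds by Lemma \ref{lem:chain}. Otherwise it lies in some $V_i$ with $i\neq l$, or in some $B(p_i,\epsilon)$ with $i\geq1$. In either case it lies in a target $\Delta''\neq D_l$. By Lemma \ref{lem:phi}(iv), $L^k(\xi)\in\delta B_{l,\Delta''}$. Hence $\xi\in\delta B$ for a component $B$ of $L^{-k}(B_{l,\Delta''})$, and $B\in\mathcal B_j$.

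By Lemma \ref{lem:phi}(iii), $\Delta'=\varphi_j(\delta B)$ is a ball containing $x$. It satisfies
\[ \Delta'\subset B(x_j,\rho_je^{\tau_{j,k-1}})\subset V_j\subset\tfrac12D_j. \]
On $\Delta'$, the iterate $f^q=\varphi_l\circ L^k\circ\varphi_j^{-1}$ is a composition of three similarities, and its image is $\Delta''$. Together with Lemma \ref{lem:chain}, this gives (iii) with $\Delta=D_j$.
\end{proof}

\begin{theorem}
\label{thm:uqr}
The mapping $f$ is uniformly $K$-quasiregular, where $K=K_3K_4$ depends only on $n$ and $d$.
\end{theorem}

\begin{proof}
Each iterate is quasiregular, so it suffices to bound $K(x,f^m)$ almost everywhere. Discard every point whose orbit meets $c$, a sphere $\partial U_j$, the exceptional set in Lemma \ref{lem:escape}, or the set where $f$ fails to be differentiable with positive Jacobian. The remaining set is forward invariant and has full measure. We show by induction on $m$ that $K(x,f^m)\leq K$ at all its points, the case $m=0$ being trivial.

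Apply Proposition \ref{prop:cases} to $x$. In case (i), $x\in U_j$, and Lemma \ref{lem:chain} with $k$ large gives $K(x,f^m)\leq K_4$. The same bound holds in cases (ii) and (iii) if $m\leq q$. Suppose that $m>q$. In case (ii), Lemma \ref{lem:escape} gives
\[ K(x,f^m)\leq K(x,f^q)\,K(f^q(x),f^{m-q})\leq K_4K_3. \]
In case (iii), $f^q$ is a similarity near $x$ and $q\geq 1$. Hence $K(x,f^m)=K(f^q(x),f^{m-q})\leq K$ by the inductive hypothesis.
\end{proof}

\section{Wandering domains and attracting cycles}

\subsection{Prescribing the dynamics on Fatou components}

Condition \eqref{eq:nu} restricts only the way in which the integers are labelled.

\begin{lemma}
\label{lem:label}
Every function $\sigma:\N\to\N$ is conjugate, by a permutation of $\N$, to a function satisfying \eqref{eq:nu}.
\end{lemma}

\begin{proof}
Let $Y_i$ be the set of points of the orbit $\{\sigma^k(i):k\geq0\}$ which lie in the orbit of no smaller integer. The sets $Y_i$ are disjoint and cover $\N$. Each consists of distinct points $\sigma^k(i)$, $0\leq k<k_i$, for some $0\leq k_i\leq\infty$. Give such a point the label $2^i(2k+1)$, so that different points receive different labels.

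Since $\sigma(Y_i)\subset Y_1\cup\cdots\cup Y_i$, every orbit eventually stays in a single $Y_i$. Its labels are then either bounded or in arithmetic progression. Now renumber the points in increasing order of their labels. The new number of a point is at most its label. After renumbering, we therefore have $\sigma^k(j)=O(k)$ as $k\to\infty$ for each $j$, which implies \eqref{eq:nu}.
\end{proof}

We can now prove our main result.

\begin{theorem}
\label{thm:main}
Let $n\geq3$ and $d\geq3$. There is $K=K(n,d)$ with the following property. For every function $\sigma:\N\to\N$, there exist a uniformly $K$-quasiregular mapping $f:\R^n\to\R^n$ of polynomial type and degree $d$, and distinct bounded components $U_1,U_2,\ldots$ of $F(f)$, such that:
\begin{enumerate}[(i)]
\item for each $j$, the first of the sets $f(U_j),f^2(U_j),\ldots$ that belongs to $\{U_1,U_2,\ldots\}$ is $U_{\sigma(j)}$;
\item the basin of infinity is connected, and every other component of $F(f)$ is a round ball which is mapped onto some $U_j$ by an iterate $f^q$, $q\geq0$;
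\item if $j$ is periodic under $\sigma$, then the centre of $U_j$ belongs to a superattracting cycle which attracts all of $U_j$;
\item every component of $J(f)$ is a point or a round sphere.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem:label}, we may assume \eqref{eq:nu}. Let $f$ and $U_j$ be as in section 4, so that $f$ is uniformly $K$-quasiregular by Theorem \ref{thm:uqr}.

Let $BO(f)$ be the set of points with bounded orbit. Since $|f(x)|\geq2|x|$ for $|x|\geq R$, this set is compact and completely invariant, and the iterates tend to infinity locally uniformly on its complement. The iterates are uniformly bounded on $BO(f)$, and so are normal on its interior. They are not equicontinuous at any point of its boundary. Hence $J(f)=\partial BO(f)$. If the complement of $BO(f)$ had a bounded component, the iterates would be uniformly bounded on its boundary. Being open mappings, they would then be uniformly bounded on the component itself, which is impossible. Thus the basin of infinity is connected.

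By \eqref{eq:HP} and \eqref{eq:return},
\begin{equation}
\label{eq:onU}
f^j(x_j+\rho_jy)=x_{\sigma(j)}+\rho_{\sigma(j)}P(y),\qquad |y|\leq1,
\end{equation}
while $f^m(\overline{U_j})\subset B(0,\epsilon)$ for $1\leq m<j$. This gives the return property in (i), and shows that $\overline{U_j}\subset BO(f)$. On the other hand, by \eqref{eq:chain}, the sphere $\partial B(x_j,\rho_je^{\tau_{j,k}})$ is mapped by $f^{m_{j,k}}$ into $\partial V_{\sigma^k(j)}\subset X$. By Lemma \ref{lem:escape}, it lies in the basin of infinity. These spheres shrink to $\partial U_j$ by \eqref{eq:tau}. Therefore $\overline{U_j}$ is a component of $BO(f)$, its boundary lies in $J(f)$, and $U_j$ is a component of $F(f)$. The $U_j$ are distinct because the $D_j$ are disjoint.

If $\sigma^k(j)=j$ with $k\geq 1$, then \eqref{eq:onU} shows that $f^{m_{j,k}}$ on $U_j$ is conjugate by a similarity to $P^k$ on the unit ball. This proves (iii).

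We now find the other components of $BO(f)$. Let $x\in BO(f)$, and suppose that its orbit does not contain $c$. By Lemma \ref{lem:escape}, case (ii) of Proposition \ref{prop:cases} holds at no point of this orbit. Apply case (iii) successively to $x$, to $f^q(x)$, and so on, stopping as soon as case (i) holds. Pulling back by the resulting similarities, we obtain nested balls $\Delta_0\supset\Delta_1\supset\cdots$ containing $x$, where $\Delta_0\in\T_0$ and each radius is at most half the previous one. Each $\Delta_i$ is mapped onto a member of $\T_0$ by an iterate which is a similarity on it. Hence $\partial\Delta_i$ lies in the basin of infinity.

If the process never stops, then $\{x\}$ is a component of $BO(f)$. If it stops, then an iterate maps some $\Delta_i$ onto some $D_j$ by a similarity, and sends $x$ into $\overline{U_j}$. By complete invariance, the component of $BO(f)$ containing $x$ is the closed ball in $\Delta_i$ that corresponds to $\overline{U_j}$. Any component not yet accounted for lies in the backward orbit of $c$, which is countable, and so is a single point. Since $J(f)=\partial BO(f)$, parts (ii) and (iv) follow.
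\end{proof}

\subsection{Consequences}

Two Fatou components belong to the same {\it grand orbit} if their forward orbits meet a common component.

\begin{corollary}
\label{cor:main}
Let $n\geq3$ and $d\geq3$, and let $k,l\in\{0,1,2,\ldots,\infty\}$ be not both zero. There is a uniformly quasiregular mapping of $\R^n$, of polynomial type and degree $d$, with exactly $k$ grand orbits of wandering domains and exactly $l$ attracting cycles in $\R^n$. In particular, uniformly quasiregular mappings of $S^n$ can have wandering domains, and can have infinitely many attracting cycles.
\end{corollary}

\begin{proof}
Partition $\N$ into infinite sets, $k$ of a first kind and $l$ of a second kind. Let $\sigma$ send each element of a set of the first kind to the next element of that set, and each element of a set of the second kind to the least element of that set. By Theorem \ref{thm:main}(i) and (ii), the grand orbits of bounded Fatou components correspond bijectively to the sets in the partition. For a set of the first kind, the orbit of each such component visits infinitely many components. It is therefore not eventually periodic, and so wanders. For a set of the second kind, Theorem \ref{thm:main}(iii) shows that all points of these components are attracted to a single superattracting cycle. Every attracting cycle in $\R^n$ lies in bounded periodic Fatou components, so there are no others.
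\end{proof}

\begin{example}
Let $\sigma(j)=j+1$. Then
\[ \nu_j=\frac{\lambda j}{\lambda-1}+\frac{\lambda}{(\lambda-1)^2}, \]
so the radii $\rho_j$ decrease geometrically. Every bounded Fatou component wanders, and the orbit of $U_1$ is
\[ U_1,\quad U_2,\quad \Lambda^{-1}\cdot U_3,\quad U_3,\quad \Lambda^{-2}\cdot U_4,\quad \Lambda^{-1}\cdot U_4,\quad U_4,\quad\ldots \]
The limit functions of the iterates on $U_1$ are the constants $0$ and $\Lambda^{-k}c$, for $k\geq0$. Thus the orbit accumulates both at a repelling fixed point and at a branch point in the Julia set.
\end{example}

\begin{remark}
Branner and Hubbard \cite{BH} showed that, for a cubic polynomial, every component of the filled Julia set is either a point or eventually periodic. The closed balls $\overline{U_j}$ in the last example, with $d=3$, show that this also fails for $n\geq3$. Theorem \ref{thm:main} further shows that the expansion hypothesis in \cite{FM} cannot be omitted from either of the two conclusions recalled in the introduction.
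\end{remark}

Our construction uses two sheets for the branching and a third for the repelling fixed point. It also requires each wandering orbit to meet the branch set infinitely often. We do not know whether either feature is necessary.

\begin{question}
Let $n\geq3$. Can a uniformly quasiregular mapping of $S^n$ of degree two have a wandering domain? Can a uniformly quasiregular mapping of any degree have a wandering domain whose orbit avoids the branch set?
\end{question}

\end{document}
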